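# Random walks on growing domains: Rayleigh monotonicity fails and the volume test holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dembo, Huang and Sidoravicius made three conjectures in 2014 about simple random walk on deterministically growing graphs. Li and Park recently proved one of them. We settle the other two. The monotonicity conjecture is false: for every $d\ge3$ there are finite connected domains $D_t\subseteq D'_t$, increasing to $\mathbb Z^d$, such that the walk is transient on the smaller domains and recurrent on the larger ones. The two domains can be within distance one of each other and have asymptotically equal volumes. The universality conjecture is true: on domains comparable to balls of radius $f(t)$, the walk is recurrent exactly when $\int f(t)^{-d}\,dt=\infty$.

## 1. Introduction

A *growing graph* is a deterministic sequence $G_0\subseteq G_1\subseteq\cdots$ of connected, locally finite graphs, each with at least one edge. The simple random walk on it chooses $X_{t+1}$ uniformly among the neighbours of $X_t$ in $G_t$. We identify subsets of $\mathbb Z^d$ with their induced subgraphs.

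Dembo, Huang and Sidoravicius [DHS], whose time index differs from ours by one, made the following conjectures.

* **Universality** (Conjecture 1.2). Let $d\ge3$, and let $f$ be positive, nondecreasing and unbounded. Suppose that the growing domains $D_t\subset\mathbb Z^d$ satisfy, for some constant $C$,
$$\{x\in\mathbb Z^d:\|x\|_2<f(t)\}\subseteq D_t\subseteq\{x\in\mathbb Z^d:\|x\|_2\le Cf(t)\}.\tag{1.1}$$
Then, almost surely, the walk returns to the origin finitely often if and only if $J_f:=\int_0^\infty f(t)^{-d}\,dt<\infty$.

* **Monotonicity** (Conjecture 1.8). Let $G_t\subseteq G'_t$ be growing graphs of uniformly bounded degree. If the walk on $(G_t)$ almost surely returns to its starting point finitely often, then so does the walk on $(G'_t)$ started from the same point.

* **Recurrent limits** (Conjecture 1.10). If $\bigcup_tG_t$ is a recurrent graph of bounded degree, then the walk on $(G_t)$ is recurrent.

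For graphs that do not depend on time, the second conjecture is Rayleigh's monotonicity principle.

### Previous results

Li and Park [LP] proved the third conjecture in September 2026. They also proved that the walk is transient whenever $G_0$ is transient and the limiting degrees are finite, and they settled the related conjectures of Amir, Benjamini, Gurel-Gurevich and Kozma [ABGK]. Their theorems give monotonicity when one of the two sequences is constant in time. Without the degree bound, monotonicity fails for a simple reason: one can join the origin directly to every site of a distant annulus [DHS, Remark 1.9].

The transient half of universality is [DHS, Theorem 1.4(a)]: under (1.1), if $J_f<\infty$, then almost surely every site is visited finitely often. The recurrent half was proved there for dilates of a fixed star-shaped uniform domain, when $f$ is a step function with separated scales.

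Further criteria for transience or weak recurrence appear in [DHMP, H], and expected numbers of returns on growing boxes are treated in [KKS]. In November 2026, Moumeni [M] proved almost sure recurrence for uniformly elliptic lazy walks on growing boxes. His condition is $\sum_n(L_n-\lceil aR_n^2\rceil)_+R_n^{-d}=\infty$, where the box of radius $R_n$ is used for $L_n$ steps and $a$ is a suitable constant.

To my knowledge, the first two conjectures have remained open.

### New results

**Theorem 1 (monotonicity is false).** Let $d\ge3$. There are deterministic finite connected sets $D_t\subseteq D'_t\subset\mathbb Z^d$, with $0\in D_0$, $D_t\uparrow\mathbb Z^d$ and $D'_t\uparrow\mathbb Z^d$, such that the walks started at $0$ have the following properties.

1. On $(D_t)$, the expected number of visits to every site is finite.
2. On $(D'_t)$, almost surely every site is visited infinitely often.

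Moreover, every site of $D'_t\setminus D_t$ is adjacent to $D_t$, the ratio $|D'_t|/|D_t|$ tends to $1$, and the graph distances satisfy $\operatorname{dist}_{D'_t}\le\operatorname{dist}_{D_t}\le2\operatorname{dist}_{D'_t}$ on $D_t$.

Thus recurrence of growing graphs of bounded degree is also not invariant under uniform rough isometry. The restriction $d\ge3$ is necessary, by [LP].

**Theorem 2 (volume test).** Let $G_t=(V_t,E_t)$ be a growing graph with every $G_t$ finite. Let $x\ne o$ be vertices of $G_s$. Start the walk at $x$ at time $s$, and let $\tau$ be the hitting time of $o$. Then
$$\sum_{t\ge s}\frac{\mathbb P(\tau>t)^2}{|E_t|}\le R_{\rm eff}^{G_s}(x,o),\tag{1.2}$$
where $R_{\rm eff}$ denotes effective resistance. In particular, if $\sum_t|E_t|^{-1}=\infty$, then almost surely every vertex of $\bigcup_tV_t$ is visited infinitely often.

No assumption is made on shape, degrees or regularity of growth.

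**Corollary 3 (universality is true).** Under (1.1), almost surely every site is visited finitely often if $J_f<\infty$, and infinitely often if $J_f=\infty$.

### Method

The counterexample is a ratchet, and we analyse it by the method of Kondratyev, Urbano and Vorotnikov [KUV, Sections 2–3]. For a periodically driven Fokker–Planck equation, they express the long-run velocity as a linear functional of the unique periodic solution. They then evaluate this functional in the adiabatic limit, using exponential relaxation to replace the fast dynamics by its steady state.

We apply these two steps to the rate at which local time accumulates in a row of rooms with oscillating volumes. With three rooms, widening a corridor can slightly increase this rate. The main new step is to iterate the adiabatic limit, replacing each room by a fast ratchet. The iteration, which resembles reiterated homogenization [BLP], makes the increase arbitrarily large (Section 3).

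Sections 4 and 5 realize these ratchets as growing subsets of $\mathbb Z^d$. Oscillating volumes are made increasing by multiplying them by a growing common factor, a device noted for conductances in [ABGK, HK].

The proof of Theorem 2 is short and independent of the rest. It sharpens the energy estimates of [LP, Lemma 2.3] and [M, Lemma 3.2] by keeping the dissipation term that they discard.

**Notation.** On a finite graph, write
$$\langle f,h\rangle=\sum_xf(x)h(x),\qquad \Delta f(x)=\sum_{y\sim x}(f(y)-f(x)),$$
$$\mathcal E(f,h)=-\langle\Delta f,h\rangle=\sum_{\{x,y\}\in E}(f(x)-f(y))(h(x)-h(y)),$$
and $\mathcal E(f)=\mathcal E(f,f)$.

## 2. The volume test

**Proof of Theorem 2.** Put $\nu_t(y)=\mathbb P(X_t=y,\ \tau>t)$. Let $\mathcal E_t$ be the energy form of $G_t$. For a measure $\nu$ on $V_t\setminus\{o\}$, define
$$W_t(\nu)=\sup_{f(o)=0}\{2\langle\nu,f\rangle-\mathcal E_t(f)\}\ge0 .$$
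Dirichlet's principle gives $W_s(\nu_s)=R^{G_s}_{\rm eff}(x,o)$. Since $\nu_{t+1}$ is supported on $V_t\setminus\{o\}$ and $\mathcal E_{t+1}\ge\mathcal E_t$, we have
$$W_{t+1}(\nu_{t+1})\le W_t(\nu_{t+1}).\tag{2.1}$$

Fix $t$. Equip the functions on $V_t$ that vanish at $o$ with the inner product $(f,h)=\sum_y\deg_t(y)f(y)h(y)$. Let $Q$ be the transition operator of $G_t$ killed at $o$. It is self-adjoint, and $\mathcal E_t(f)=(f,(I-Q)f)$. Because $G_t$ is connected, $I-Q$ is positive definite.

Put $\rho=\nu_t/\deg_t$, so that $\nu_{t+1}/\deg_t=Q\rho$. Completing the square gives
$$W_t(\nu_t)=(\rho,(I-Q)^{-1}\rho),\qquad W_t(\nu_{t+1})=(Q\rho,(I-Q)^{-1}Q\rho).$$
Subtracting and applying Cauchy–Schwarz,
$$\begin{aligned}
W_t(\nu_t)-W_t(\nu_{t+1})&=(\rho,(I+Q)\rho)=\sum_{\{y,z\}\in E_t}(\rho(y)+\rho(z))^2\\
&\ge\frac1{|E_t|}\Big(\sum_y\deg_t(y)\rho(y)\Big)^2=\frac{\mathbb P(\tau>t)^2}{|E_t|}.
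\end{aligned}$$
Summing over $t$ and using (2.1) proves (1.2).

If $\sum_t|E_t|^{-1}=\infty$, then (1.2) forces $\mathbb P(\tau=\infty)=0$. This holds for every starting vertex and every $s$ with $o\in V_s$. By the Markov property, $o$ is almost surely visited after every such time. ∎

**Proof of Corollary 3.** The case $J_f<\infty$ is [DHS, Theorem 1.4(a)], stated above. Under (1.1) we have $|E_t|\le C'f(t)^d$. Since $f$ is monotone, $J_f=\infty$ implies $\sum_t|E_t|^{-1}=\infty$, and Theorem 2 applies. ∎

## 3. Ratchets on a finite path

In this section time is continuous. Products and quotients of vectors are taken componentwise, and $|\cdot|$ is the $\ell^1$ norm.

### 3.1 The periodic solution and the local-time rate

Give the path $\{1,\dots,n\}$ positive conductances $c=(c_1,\dots,c_{n-1})$. Set $c_0=c_n=0$ and
$$(K_cf)_i=c_{i-1}(f_i-f_{i-1})+c_i(f_i-f_{i+1}).$$
A *schedule* is a measurable function $t\mapsto v(t)\in(0,\infty)^n$ that is bounded and bounded away from zero. Consider the equation
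$$\dot m(t)=-K_c\big(m(t)/v(t)\big).\tag{3.1}$$
It is the forward equation of the Markov chain that jumps from $i$ to $i+1$ at rate $c_i/v_i(t)$, and from $i$ to $i-1$ at rate $c_{i-1}/v_i(t)$. A *probability solution* is a solution whose values are probability vectors. We think of $v_i$ as the volume of room $i$, and of $m_i/v_i$ as the density there.

**Lemma 4.** Let $v$ have period $T$.

(a) Equation (3.1) has a unique $T$-periodic probability solution $q$. There are $C,\gamma>0$ such that every solution $\xi$ with $\sum_i\xi_i=0$ satisfies $|\xi(t)|\le Ce^{-\gamma(t-s)}|\xi(s)|$ for $t\ge s$.

(b) The number
$$\lambda(c,v)=\frac1T\int_0^T\frac{q_i(t)}{v_i(t)}\,dt\tag{3.2}$$
is positive and does not depend on $i$. There is a constant $C$ such that every probability solution on any interval $[s,t]$ satisfies
$$\Big|\int_s^t\frac{m_i}{v_i}-(t-s)\lambda(c,v)\Big|\le C.\tag{3.3}$$

(c) Suppose that $c^k\to c$ and $v^k\to v$ almost everywhere, where the $v^k$ have period $T$ and common positive upper and lower bounds. Then $\lambda(c^k,v^k)\to\lambda(c,v)$.

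*Proof.* The transition matrix over one period has positive entries. It therefore has a unique invariant probability vector, and it strictly contracts vectors of sum zero in $\ell^1$. All transition matrices are $\ell^1$ contractions, so (a) follows.

Integrating (3.1) over a period gives $K_c\int_0^Tq/v=0$. The kernel of $K_c$ consists of the constants, so (3.2) does not depend on $i$. It is positive because $\sum_iq_i=1$. Applying (a) to $m-q$ gives (3.3).

In (c), the periodic solutions $q^k$ are uniformly Lipschitz. By dominated convergence, every uniform limit point is a periodic probability solution for $(c,v)$, and so equals $q$. Now pass to the limit in (3.2). ∎

We call $\lambda(c,v)$ the *local-time rate*. It plays the role of the bulk velocity in [KUV]. Directly from the definitions, for $\alpha>0$,
$$\lambda(\alpha c,\alpha v)=\alpha^{-1}\lambda(c,v),\qquad \lambda(\alpha c,v(\alpha\,\cdot))=\lambda(c,v).\tag{3.4}$$

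Call $c'$ a *partial doubling* of $c$ if $c'_i\in\{c_i,2c_i\}$ for every $i$. The goal of this section is the following result.

**Proposition 5.** The ratio $\lambda(c',v)/\lambda(c,v)$ is unbounded over all finite paths, conductances $c$, partial doublings $c'$ and periodic schedules $v$.

### 3.2 Three rooms

We first find a partial doubling that increases the rate, even when it is followed by multiplication of all conductances by a prescribed factor $r$. The underlying fact is that squaring is not monotone on positive semidefinite matrices.

**Lemma 6.** Let $n=3$, $c=(2,1)$ and $c'=(2,2)$. For every $r>0$ there is a periodic schedule $v$ such that $\lambda(rc',v)>\lambda(c,v)$.

*Proof.* Let $w=(1,\,1/(8r^2),\,1)$ and $(f,h)_w=\sum_iw_if_ih_i$. For a vector $a\in\mathbb R^3$, chosen below, and small $\varepsilon>0$, set
$$v_i(t)=\frac{w_i}{1+\varepsilon a_i\cos t}.$$
For conductances $b$, define $A_bf=(K_bf)/w$. This operator is self-adjoint and nonnegative for $(\cdot,\cdot)_w$, and its kernel consists of the constants.

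Write the periodic solution for $(b,v)$ as $q=wf/|w|$. Then
$$\dot f=-A_b\big((1+\varepsilon a\cos t)f\big),\qquad (f,1)_w=|w|.$$
Averaging (3.2) over $i$ with weights $w_i/|w|$ gives
$$\lambda(b,v)=\frac1{|w|}+\frac{\varepsilon}{2\pi|w|^2}\int_0^{2\pi}(a,f(t))_w\cos t\,dt .$$

The period map depends analytically on $\varepsilon$, and its eigenvalue $1$ is simple. Hence $f=1+\varepsilon f_1+O(\varepsilon^2)$ uniformly in $t$. Here $f_1$ is the unique periodic solution, orthogonal to the constants, of $\dot f_1+A_bf_1=-A_ba\cos t$. Direct substitution shows that
$$f_1(t)=-(I+A_b^2)^{-1}\big(A_b^2a\cos t+A_ba\sin t\big).$$
Therefore
$$\lambda(b,v)=\frac1{|w|}+\frac{\varepsilon^2}{2|w|^2}\Big[(a,(I+A_b^2)^{-1}a)_w-\|a\|_w^2\Big]+O(\varepsilon^3).\tag{3.5}$$

Put $A=A_c$, $A'=A_{rc'}$ and $h=(-1,0,1)$. Since $K_bh=(-b_1,\,b_1-b_2,\,b_2)$,
$$\|Ah\|_w^2=5+8r^2,\qquad\|A'h\|_w^2=8r^2 .$$
Choose $a=(I+A^2)h$. Then
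$$(a,(I+A^2)^{-1}a)_w=(a,h)_w=\|h\|_w^2+\|Ah\|_w^2 .$$
For positive definite $B$ we have $(a,B^{-1}a)_w\ge2(a,h)_w-(h,Bh)_w$. Thus
$$(a,(I+A'^2)^{-1}a)_w\ge2(a,h)_w-\|h\|_w^2-\|A'h\|_w^2=(a,(I+A^2)^{-1}a)_w+5 .$$
By (3.5), $\lambda(rc',v)>\lambda(c,v)$ for sufficiently small $\varepsilon$. ∎

### 3.3 Replacing each room by a fast ratchet

Take an *outer* system $(c,v)$ on $n$ sites with period $T$, and a periodic *inner* system $(b,y)$ on $p$ sites. For $N\ge1$, define a system $(c^N,v^N)$ on the path of $np$ sites $(i,j)$, ordered lexicographically, as follows.

* The edge from $(i,j)$ to $(i,j+1)$ has conductance $Nb_j$.
* The edge from $(i,p)$ to $(i+1,1)$ has conductance $c_i$.
* The schedule has period $T$, and for $0\le t<T$ it is
$$v^N_{ij}(t)=v_i(t)\,y_j(N\tau_i(t)),\qquad \tau_i(t)=\int_0^t\frac{ds}{v_i(s)} .$$

The schedule $v^N$ depends on neither $b$ nor $c$.

**Lemma 7 (adiabatic limit).** Let $\ell=\lambda(b,y)$. Then $\lambda(c^N,v^N)\to\lambda(c,v/\ell)$ as $N\to\infty$.

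*Proof.* We work on $[0,T]$, and all constants are independent of $N$. Let $m$ be the periodic probability solution for $(c^N,v^N)$. Put $u_{ij}=m_{ij}/v^N_{ij}$ and $M_i=\sum_jm_{ij}$. The $u_{ij}$ are uniformly bounded, and
$$\dot M_i=c_{i-1}(u_{i-1,p}-u_{i,1})+c_i(u_{i+1,1}-u_{i,p}).\tag{3.6}$$
In particular, $\dot M_i=O(1)$.

Let $q$ be the periodic probability solution for $(b,y)$. Fix $i$, and define $\xi(t)\in\mathbb R^p$ by
$$\xi_j(t)=m_{ij}(t)-M_i(t)\,q_j(N\tau_i(t)).$$
This vector has sum zero and satisfies
$$\dot\xi=-N\dot\tau_i\,K_b\big(\xi/y(N\tau_i)\big)+\zeta .$$
The forcing $\zeta$ consists of the fluxes from the adjacent blocks and the term $-\dot M_i\,q(N\tau_i)$. It is bounded and has sum zero.

The homogeneous equation is the inner equation run with the clock $N\tau_i$, and $\dot\tau_i$ is bounded below. Lemma 4(a) and Duhamel's formula therefore give
$$|\xi(t)|\le Ce^{-\gamma'Nt}+C/N$$
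for some $\gamma'>0$. Hence $\int_0^T|\xi|=O(1/N)$.

By Lemma 4(b), the function $\Phi_j(s)=\int_0^s(q_j/y_j-\ell)$ is bounded. Since $\dot\tau_i=1/v_i$,
$$\int_0^tu_{ij}=\ell\int_0^t\frac{M_i}{v_i}+\frac1N\int_0^tM_i(s)\,\frac{d}{ds}\Phi_j(N\tau_i(s))\,ds+O(1/N).$$
Integrate the middle term by parts and use $\dot M_i=O(1)$. This gives, for all $i,j$ and uniformly in $t$,
$$\int_0^tu_{ij}=\ell\int_0^t\frac{M_i}{v_i}+O(1/N).\tag{3.7}$$

Substituting in (3.6),
$$M(t)=M(0)-\int_0^tK_c(\ell M/v)+O(1/N),\qquad M(T)=M(0).$$
The functions $M$ are uniformly Lipschitz. Every limit point is a periodic probability solution for $(c,v/\ell)$, so $M$ converges uniformly to that unique solution. Taking $t=T$ in (3.7) proves the lemma. ∎

**Proof of Proposition 5.** Let $\mathcal S$ be the set of attainable ratios. It contains $1$. Suppose that $r_*=\sup\mathcal S$ is finite. By Lemma 6, there are $c$, a partial doubling $c'$ and a periodic $v$ with
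$$\lambda(r_*c',v)>\lambda(c,v).\tag{3.8}$$

Let $r\in\mathcal S$ be attained by $(b,b',y)$. By (3.4), we may assume that $\lambda(b,y)=1$ and $\lambda(b',y)=r$. Perform the substitution twice: first with outer system $(c,v)$ and inner system $(b,y)$, then with outer system $(c',v)$ and inner system $(b',y)$.

The two resulting systems have the same schedule, and the conductances of the second are a partial doubling of those of the first. Their ratio of rates therefore belongs to $\mathcal S$ for every $N$. Lemma 7 and (3.4) give
$$r_*\ge\frac{\lambda(c',v/r)}{\lambda(c,v)}=r\,\frac{\lambda(rc',v)}{\lambda(c,v)} .$$
Let $r$ tend to $r_*$ along a sequence in $\mathcal S$. By Lemma 4(c), we obtain $\lambda(r_*c',v)\le\lambda(c,v)$, contradicting (3.8). ∎

We will use the following finite-time form.

**Corollary 8.** For every $\varepsilon>0$ there are conductances $c$, a partial doubling $c'$, and a schedule $v$ that is a step function on $[0,1]$, with the following property. For every $s\in[0,1]$, and all probability solutions $m$ for $(c,v)$ and $m'$ for $(c',v)$ on $[s,1]$,
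$$\int_s^1\frac{m_1}{v_1}\le\varepsilon,\qquad\Big|\int_s^1\frac{m'_1}{v_1}-(1-s)\Big|\le\varepsilon .$$

*Proof.* Choose a periodic example with ratio greater than $2/\varepsilon$. By Lemma 4(c), we may take $v$ to have finitely many steps per period. By (3.4), we may arrange that $\lambda(c',v)=1$, and then $\lambda(c,v)<\varepsilon/2$. Replacing $(c,c',v)$ by $(Nc,Nc',v(N\,\cdot))$ preserves both rates and divides the constants in (3.3) by $N$. Take $N$ large. ∎

## 4. Rooms and corridors in $\mathbb Z^d$

Fix $d\ge3$. Let $p_k(x)$ be the law at time $k$ of simple random walk on the whole of $\mathbb Z^d$, started at $0$, and let $g=\sum_{k\ge0}p_k$. We use the standard facts that $\|p_k\|_\infty\to0$, that $g\le g(0)<\infty$, and that $g(x)\to0$ as $x\to\infty$.

Fix conductances $c$ on $n$ sites and a step schedule $v$. Write $v=v^j$ on $[s_{j-1},s_j)$, where $0=s_0<\dots<s_J=1$. Choose numbers $\kappa_j>0$ such that
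$$1\le\kappa_1v_i^1\le\kappa_2v_i^2\le\dots\le\kappa_Jv_i^J\qquad\text{for every }i.$$

Let $L\to\infty$ through multiples of $8$. For $1\le i<n$, choose any sets $S_i=S_i(L)\subseteq\{0,\dots,L\}^{d-1}$ with $|S_i|/L\to c_i$. Define *rooms* and *corridors* by
$$R_i^j=\Big([(2i-2)L,(2i-1)L]\times[0,\kappa_jv_i^jL]\times[0,L]^{d-2}\Big)\cap\mathbb Z^d,$$
$$\Gamma_i=\{(2i-1)L+1,\dots,2iL-1\}\times S_i .$$
The *doorways* of $\Gamma_i$ are the sets $\{(2i-1)L\}\times S_i\subset R_i^j$ and $\{2iL\}\times S_i\subset R_{i+1}^j$. The domains
$$\Omega^j=\bigcup_{i\le n}R_i^j\ \cup\ \bigcup_{i<n}\Gamma_i$$
are finite, connected and nondecreasing in $j$.

In *phase* $j$, the walk takes
$$n_j=\lceil2d\,\kappa_j(s_j-s_{j-1})L^d\rceil$$
steps in $\Omega^j$. Put $t_*=\sum_jn_j$. Let $\sigma:[0,t_*]\to[0,1]$ map phase $j$ affinely onto $[s_{j-1},s_j]$. Its slope there is $\theta_j\sim(2d\kappa_jL^d)^{-1}$. Finally, let
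$$B_L=\{L/4,\dots,3L/4\}^d,$$
which lies inside the first room.

**Proposition 9.** Start the walk at $x\in B_L$ at an integer time $t_0\in[0,t_*)$. For $z\in B_L$, let $N_z$ be the number of visits to $z$ during $[t_0,t_*)$. Let $m$ solve (3.1) with $m(\sigma(t_0))=(1,0,\dots,0)$, and put
$$\Lambda=\int_{\sigma(t_0)}^1\frac{m_1}{v_1}.$$
Then, uniformly in $t_0,x,z$ as $L\to\infty$,
$$2d\Lambda-\mathbb E\,g(X_{t_*}-z)-o(1)\ \le\ \mathbb EN_z\ \le\ 2d\Lambda+g(x-z)+o(1).\tag{4.1}$$
If $t_0=0$, then also, uniformly in $x$,
$$\sup_{y\in\mathbb Z^d}\mathbb E\,g(X_{t_*}-y)=o(1).\tag{4.2}$$

*Proof.* Constants may depend on the fixed data, but not on $L$. Let $\mu_t$ be the law of $X_t$. Put $\rho_t=\mu_t/\deg_t$, with degrees taken in the domain used at step $t$. In that domain, $\mu_{t+1}-\mu_t=\Delta\rho_t$.

Consider integers $t_0\le t_1<t_2$ such that the steps $t_1,\dots,t_2-1$ all belong to one phase $j$. Write $R_i=R_i^j$ and $H=\sum_{t=t_1}^{t_2-1}\rho_t$. On $\Omega^j$,
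$$\Delta H=\mu_{t_2}-\mu_{t_1}.\tag{4.3}$$
All estimates below are uniform in $t_1,t_2$. The degree-weighted mean of $H$ on $R_i$ is
$$\bar H_i=\frac{\sum_{t=t_1}^{t_2-1}\mu_t(R_i)}{\sum_{y\in R_i}\deg(y)}=(1+o(1))\,\frac{\theta_j}{v_i^j}\sum_{t=t_1}^{t_2-1}\mu_t(R_i)=O(1).\tag{4.4}$$

*Step 1: averages of $H$ inside a room.* Let $\beta=2d/(d-2)$, and let $\mathcal E_{R_i}$ be the energy over the edges of $R_i$. The Sobolev–Poincaré inequality gives a number $\alpha$ such that
$$\|H-\alpha\|_{\ell^\beta(R_i)}\le C\,\mathcal E_{R_i}(H)^{1/2}.\tag{4.5}$$
This is the classical inequality on a Euclidean box, applied to the multilinear interpolation of $H$. It is scale invariant, so $C$ depends only on $d$ and a bound on the aspect ratios of the box.

Let $\tilde H$ be the function on $\Omega^j$ obtained by truncating $H$ to the interval $[\min_{R_i}H,\max_{R_i}H]$. Every edge contributes nonnegatively to $\mathcal E(H,\tilde H)$, and $\tilde H=H$ on $R_i$. By (4.3) and (4.5),
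$$\mathcal E_{R_i}(H)\le\mathcal E(H,\tilde H)=\langle\mu_{t_1}-\mu_{t_2},\tilde H\rangle\le\max_{R_i}H-\min_{R_i}H\le2C\,\mathcal E_{R_i}(H)^{1/2}.$$
Thus $\mathcal E_{R_i}(H)=O(1)$.

For a probability measure $\nu$ on $R_i$, Hölder's inequality now gives $|\langle\nu,H\rangle-\alpha|\le C\|\nu\|_\infty^{1/\beta}$. The normalized degree measure on $R_i$ has supremum at most $2/|R_i|\le2\|\nu\|_\infty$. Applying the estimate to both measures yields
$$|\langle\nu,H\rangle-\bar H_i|\le C\|\nu\|_\infty^{1/\beta}.\tag{4.6}$$
In particular, $H=O(1)$ on the rooms. Also, the average of $H$ over a doorway in $R_i$ is $\bar H_i+o(1)$, because the number of sites in the doorway tends to infinity.

*Step 2: time spent in the corridors.* Define
$$\chi(y)=(y_1-(2i-1)L)(2iL-y_1)\quad\text{on }\Gamma_i,$$
and $\chi=0$ elsewhere. Then $\Delta\chi$ equals $-2$ on $\Gamma_i$, equals $L-1$ on its doorways, and vanishes elsewhere. Pairing (4.3) with $\chi$ gives
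$$2\sum_{\Gamma_i}H=(L-1)\sum_{\text{doorways of }\Gamma_i}H+\langle\chi,\mu_{t_1}-\mu_{t_2}\rangle=O(L^2).$$
Since degrees are at most $2d$ and $d\ge3$,
$$\theta_j\sum_{t=t_1}^{t_2-1}\mu_t(\Gamma_i)=O(L^{2-d})=o(1).\tag{4.7}$$

*Step 3: convergence to (3.1).* Let $\phi_i$ be the function of the first coordinate that equals $1$ on room $i$, equals $0$ on the other rooms, and interpolates linearly along the corridors. Put $M_i(t)=\langle\phi_i,\mu_t\rangle$.

The function $\Delta\phi_i$ equals $-1/L$ on the doorways in $R_i$ and $1/L$ on the opposite doorways of the same corridors. It vanishes elsewhere. By (4.3), Step 1 and $|S_i|/L\to c_i$,
$$M(t_2)-M(t_1)=-K_c\bar H+o(1).\tag{4.8}$$

Set $\hat M(s)=M(\lfloor\sigma^{-1}(s)\rfloor)$. The difference $M_i(t)-\mu_t(R_i)$ lies between zero and the mass in the corridors. So (4.4) and (4.7) imply
$$\bar H_i=\int_{\sigma(t_1)}^{\sigma(t_2)}\frac{\hat M_i}{v_i}+o(1).\tag{4.9}$$
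There are only $J$ phases, and $\sigma$ increases by $o(1)$ in one step. Summing (4.8) over the phases therefore gives, uniformly in $s\in[\sigma(t_0),1]$,
$$\hat M(s)=(1,0,\dots,0)-\int_{\sigma(t_0)}^sK_c(\hat M/v)+o(1).$$
By Gronwall's inequality,
$$\sup_{s\in[\sigma(t_0),1]}|\hat M(s)-m(s)|=o(1).\tag{4.10}$$

*Step 4: visits to one site.* Put $k=L/8$ and $\psi(y)=\sum_{l<k}p_l(y-z)$. The support of $\psi$ and all its neighbours lie in the interior of $[0,L]^d$. Hence, in every phase,
$$\Delta\psi=2d\,\big(p_k(\cdot-z)-\mathbf 1_{\{z\}}\big).$$
Pair (4.3) with $\psi$, and apply (4.6) to $\nu=p_k(\cdot-z)$. This gives
$$\sum_{t=t_1}^{t_2-1}\mu_t(z)=2dH(z)=2d\bar H_1+\langle\psi,\mu_{t_1}-\mu_{t_2}\rangle+o(1).$$
Sum over the phases. The terms containing $\psi$ telescope, so (4.9) and (4.10) give
$$\mathbb EN_z=2d\Lambda+\psi(x)-\mathbb E\,\psi(X_{t_*})+o(1).$$
Since $0\le\psi\le g(\cdot-z)$, this proves (4.1).

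*Step 5: the final law is spread out.* Let $t_0=0$. During its first $k$ steps the walk does not reach the boundary of the first room. Hence $\|\rho_k\|_\infty\le\|p_k\|_\infty$. At every step,
$$\mu_{t+1}(y)=\sum_{y'\sim y}\rho_t(y')\le\deg_t(y)\,\|\rho_t\|_\infty .$$
Degrees do not decrease, so $\|\rho_t\|_\infty$ is nonincreasing. It follows that $\|\mu_{t_*}\|_\infty\le2d\|p_k\|_\infty=o(1)$. For every $\eta>0$ the set $\{g>\eta\}$ is finite, and
$$\mathbb E\,g(X_{t_*}-y)\le\eta+g(0)\,|\{g>\eta\}|\,\|\mu_{t_*}\|_\infty .$$
This proves (4.2). ∎

## 5. Proof of Theorem 1

We construct one stage and then concatenate stages. Put $\delta=d/(3d+g(0))>0$.

**Lemma 10.** Let $F\subset\mathbb Z^d$ be finite and let $0<\eta<1$. There are nondecreasing sequences of finite connected sets
$$F\subseteq D_t\subseteq D'_t\subset\mathbb Z^d,\qquad0\le t<t_*,$$
with the following properties for all $x,z\in F$. The walks start at $x$ at time $0$, primes refer to the walk on $(D'_t)$, and $N_z$ counts the visits to $z$ during $[0,t_*)$.

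(a) $\mathbb E_xN_z\le g(x-z)+\eta$.

(b) $\sup_{y\in\mathbb Z^d}\mathbb E_x\,g(X_{t_*}-y)\le\eta$.

(c) $\mathbb P'_x(N_z\ge1)\ge\delta$.

(d) Every site of $D'_t\setminus D_t$ is adjacent to $D_t$. Also $|D'_t|\le(1+\eta)|D_t|$, and $\operatorname{dist}_{D_t}\le2\operatorname{dist}_{D'_t}$ on $D_t$.

*Proof.* Take $c,c',v$ from Corollary 8 with $\varepsilon=\eta/(4d)$. For large $L$, choose
$$S_i\subseteq(3\mathbb Z)^{d-1}\cap[0,L-1]^{d-1},\qquad|S_i|=\lceil c_iL\rceil .$$
This is possible because $d-1\ge2$. Let $e=(1,0,\dots,0)\in\mathbb Z^{d-1}$, and set
$$S'_i=\begin{cases}S_i,&c'_i=c_i,\\ S_i\cup(S_i+e),&c'_i=2c_i.\end{cases}$$
Then $|S'_i|/L\to c'_i$.

Apply the construction of Section 4 to $(S_i)$ and to $(S'_i)$, with the same rooms and phase lengths. Translate both by $-(L/2,\dots,L/2)$, and call the resulting domains $D_t$ and $D'_t$. For large $L$, the translate of $B_L$ contains $F$.

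For the unprimed system, $2d\Lambda\le\eta/2$. Thus (a) and (b) follow from Proposition 9 for large $L$.

For the primed system started at time $0$, we have $\Lambda\ge1-\varepsilon$. By (4.1) and (4.2), $\mathbb E'_xN_z\ge d$ for large $L$. For every starting time, $\Lambda\le1+\varepsilon$. Hence the primed walk started at $z$ at any time has at most $3d+g(0)$ expected remaining visits to $z$. The Markov property at the first visit gives
$$d\le\mathbb E'_xN_z\le(3d+g(0))\,\mathbb P'_x(N_z\ge1),$$
which is (c).

Finally, $|D'_t\setminus D_t|=O(L^2)$ while $|D_t|\ge L^d$, so the volume bound holds for large $L$. Define a map $D'_t\to D_t$ that fixes $D_t$ and sends each added site $y$ to its neighbour $y-(0,e)\in D_t$. Each added line is adjacent only to its parent line and to the two rooms at its ends. The map therefore sends adjacent sites to sites at distance at most $2$ in $D_t$. This proves (d). ∎

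**Proof of Theorem 1.** For $k=1,2,\dots$, construct stage $k$ by Lemma 10 with $\eta=2^{-k}$ and $F=F_k$. Here $F_1=\{-1,0,1\}^d$. For $k\ge2$, $F_k$ is the union of $\{-k,\dots,k\}^d$ and the last primed domain of stage $k-1$.

Concatenate the stages. Every domain of stage $k$ contains $F_k$. Hence both sequences are nondecreasing and exhaust $\mathbb Z^d$. Both walks lie in $F_k$ when stage $k$ begins. The geometric assertions follow from (d) and the inclusion $D_t\subseteq D'_t$.

Fix $z\in\mathbb Z^d$, and let $k\ge\max(2,\|z\|_\infty)$. Let $Y_k$ be the position of the unprimed walk at the start of stage $k$. By the Markov property, (a) for stage $k$, and (b) for stage $k-1$,
$$\mathbb E[\text{number of visits to }z\text{ in stage }k]\le\mathbb E\,g(Y_k-z)+2^{-k}\le3\cdot2^{-k}.$$
These bounds are summable, and the earlier stages have finite total length. So the expected number of visits to $z$ is finite.

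By (c), the primed walk visits $z$ during each such stage with conditional probability at least $\delta$, whatever its past. The probability that it misses $z$ in $l$ given consecutive such stages is at most $(1-\delta)^l$. It therefore visits $z$ infinitely often almost surely. Since $\mathbb Z^d$ is countable, this holds simultaneously for all $z$. ∎
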